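\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PC}{\mathbb{P}_c}
\newcommand{\PF}{\mathbb{P}_f}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\ASSOC}{\mathrm{ASSOC}}
\newcommand{\CYC}{\mathrm{CYC}}
\newcommand{\SWAP}{\mathrm{SWAP}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\br}[1]{\widehat{#1}}

\title{Arithmetic Proofs: Bracket Structure and Superlinear Lower Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
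Arithmetic proofs derive polynomial identities from the ring axioms,
working with unrestricted circuits. They are the algebraic counterpart
of Extended Frege. It has been open whether any identity, explicit or
not, needs a number of proof lines that is superlinear in its size. We
settle this by recording how monomials are bracketed and letting a
finite automaton select among the bracketings. We prove the following.

\begin{itemize}
\item Over every field, a proof of the associative law for $n\times n$
  matrices needs at least $n^4/16$ lines. Writing the law with fast
  matrix multiplication gives explicit identities of degree $4$ and
  size $N$ that need $\Omega(N^{1.68})$ lines, and
  $\Omega(N^{16/9-\epsilon})$ lines in characteristic $0$.

\item The $\Omega(n^4)$ bound is tight for the schoolbook circuits. It
  continues to hold if the system is given division gates or any finite
  set of extra axiom schemes.

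\item A second automaton, combined with OpenAI's Euclidean pricing
  theorem, gives explicit identities in $n$ variables whose proofs need
  $n^{2-\epsilon}$ uses of commutativity. This answers a question of
  Hrube\v{s} up to the factor $n^\epsilon$.
\end{itemize}
\end{abstract}

\section{Introduction}

The usual way to verify a polynomial identity is to rewrite one side
into the other using the ring axioms. Hrube\v{s} and Tzameret
\cite{HT09,HT15} made this into a proof system $\PC$, whose lines are
equations between arithmetic circuits, and a subsystem $\PF$, whose
lines are equations between formulas. These systems are modelled on
Extended Frege and Frege. If every identity had a $\PC$ proof of
polynomial size, then polynomial identity testing would be in $\NP$.
The system is strong: for instance, it has polynomial-size proofs that
the determinant is multiplicative \cite{HT15}.

Lower bounds for severely restricted fragments appear in \cite{HT09}.
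For the full system only a linear lower bound has been available, as for
Extended Frege. Li and Tzameret \cite[Section 1]{LT13} record as an open
problem the proof of \emph{any} superlinear lower bound for $\PC$, over
any field and for any identities, explicit or not. We measure a proof by
its number of lines. A count of symbols can be inflated by copying a deep
circuit into line after line, whereas a bound on lines holds however the
circuits are stored.

In 2011, Hrube\v{s} \cite{Hru11} proposed counting the uses of one
axiom, commutativity of multiplication. He showed that some identity in
$n$ variables needs $\Omega(n^2)$ uses, and asked for an explicit
example. Li and Tzameret \cite{LT13} extended his argument to proof
systems for matrix identities. Both bounds are non-explicit, and both
are in terms of the number of variables. The hard identities are not
known to have small circuits, so the bounds do not exceed the size of the
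identity. The circuit lower bounds of November 2026 (see \cite{Raz26})
do not answer the question either, since a hard identity has to be made
of \emph{small} circuits.

We get past the linear bound by counting a different axiom,
associativity of multiplication. Our tool resembles that of Arvind, Joglekar
and Raja \cite{AJR15}, who gave an arithmetic version of the
Chomsky--Sch\"utzenberger theorem \cite{CS63}. They attach brackets to
the product gates of a circuit, so that each monomial displays its parse
tree. They then substitute the transition matrices of a finite automaton
for the variables, as in \cite{AJS09}, to keep only the monomials they
want. We apply two analogous steps to all the circuits of a proof at once.
Associativity is the only axiom that changes the bracketing, and for a
suitable automaton each use of it changes the filtered polynomial by a
tensor of bounded rank.

\subsection{Main results of the paper}

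Two measures are used throughout. The proof system and the hard
identities are defined in Section~\ref{sec:prelim}.

\begin{definition}
The \emph{size} of an identity $F=G$ is the total number of nodes in the
circuits $F$ and $G$. The \emph{length} of a proof is its number of
lines.
\end{definition}

\begin{definition}[\cite{Hru11}]\label{def:Q}
Let $f\in\F\langle X\rangle$ be a noncommutative polynomial that
vanishes when its variables commute. Then $Q(f)$ is the least $k$ such
that $f$ lies in a two-sided ideal generated by $k$ commutators
$g_ih_i-h_ig_i$, with $g_i,h_i\in\F\langle X\rangle$.
\end{definition}

\begin{enumerate}
\item We prove a transfer theorem (Theorem~\ref{thm:transfer}). It turns
  a proof with $k$ uses of associativity into a decomposition of an
  explicit order-$4$ tensor into $16k$ rank-one terms.

\item We deduce that the associative law for $n\times n$ matrices needs
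  proofs of length $n^4/16$ (Theorem~\ref{thm:main}). The law can be
  written with size $O(n^{\omega+\epsilon})$, where $\omega$ is the
  exponent of matrix multiplication. This gives the superlinear bound
  (Corollary~\ref{cor:superlinear}).

\item We extend the bound to several stronger systems
  (Theorem~\ref{thm:stronger}).

\item For each $\epsilon>0$ we give an explicit polynomial $f$ of
  constant degree in $n$ variables with $Q(f)\ge n^{2-\epsilon}$ for
  large $n$ (Theorem~\ref{thm:comm}). Every $f$ satisfies
  $Q(f)\le\binom n2$.
\end{enumerate}

Apart from known algorithms for matrix multiplication, the first three
items use only linear algebra. The step from proofs to ideals follows
\cite{Hru11,LT13}. Commutative nonassociative polynomials have been
used for circuit lower bounds in \cite{HWY10,FLOS20}, and the rank
argument we end with is a standard flattening in the style of Nisan
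\cite{N91}. Our bounds are polynomial: we do not prove a superpolynomial
bound for $\PC$, or any new bound for Extended Frege.
Table~\ref{tab} lists the results.

\begin{table}[!htbp]
\centering
\begin{tabular}{|l|l|l|}
\hline
\textbf{Identity} & \textbf{Lower bound} & \textbf{Remarks}\\
\hline\hline
$\ASSOC_n$, schoolbook & $n^4/16$ lines (Theorem~\ref{thm:main})
  & tight (Proposition~\ref{prop:upper})\\
\hline
$\ASSOC_n$, fast, size $N$ & $\Omega(N^{1.68})$ lines
  (Corollary~\ref{cor:superlinear}) & every field\\
 & $\Omega(N^{16/9-\epsilon})$ lines & characteristic $0$\\
\hline
$\CYC_n$, size $N$ & $\Omega(N^{4/3})$ lines
  (Corollary~\ref{cor:superlinear}) & both sides are formulas\\
\hline
$\SWAP_{d,q}=0$ & $Q\ge q^{2\cos(\pi/d)-o(1)}$ (Theorem~\ref{thm:comm})
  & $dq$ variables, $d$ fixed\\
\hline
\end{tabular}
\caption{Lower bounds proved in this paper}\label{tab}
\end{table}

\section{Preliminaries}\label{sec:prelim}

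Let $\F$ be any field. Circuits have $+$ and $\times$ gates of fan-in
two, and their leaves carry variables or elements of $\F$. For circuits
$F$ and $G$, we write $F+G$ and $F\cdot G$ for the circuits made from
disjoint copies of $F$ and $G$ and a new output gate. We write
$F\oplus G$ and $F\otimes G$ when the two subcircuits may share nodes.

A \emph{$\PC$ proof} \cite{HT15} is a sequence of equations between
circuits. Each equation is an axiom or follows from earlier ones by a
rule. The axioms are as follows, where $F,G,H$ are arbitrary circuits.
\[
\begin{array}{llcll}
\mathrm{A1} & F=F &\quad& \mathrm{A2} & F+G=G+F\\
\mathrm{A3} & F+(G+H)=(F+G)+H && \mathrm{A4} & F\cdot G=G\cdot F\\
\mathrm{A5} & F\cdot(G\cdot H)=(F\cdot G)\cdot H &&
\mathrm{A6} & F\cdot(G+H)=F\cdot G+F\cdot H\\
\mathrm{A7} & F+0=F && \mathrm{A8} & F\cdot 0=0\\
\mathrm{A9} & F\cdot 1=F &&
\mathrm{A10} & \text{true equations $a=b+c$, $a=b\cdot c$ in $\F$}\\
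\mathrm{C1} & F\oplus G=F+G && \mathrm{C2} & F\otimes G=F\cdot G
\end{array}
\]
The rules are
\[
\frac{F=G}{G=F}\qquad
\frac{F=G\quad G=H}{F=H}\qquad
\frac{F_1=G_1\quad F_2=G_2}{F_1+F_2=G_1+G_2}\qquad
\frac{F_1=G_1\quad F_2=G_2}{F_1\cdot F_2=G_1\cdot G_2}.
\]
An equation is provable exactly when its two sides compute the same
commutative polynomial. A line may be reused any number of times, and a
proof may involve variables that do not occur in its conclusion. A $\PF$
proof is a $\PC$ proof in which all circuits are formulas.

A \emph{bilinear circuit} for the product of $n\times n$ matrices $U$
and $V$ works in three stages. It computes linear forms $\lambda_r(U)$
and $\mu_r(V)$, then the products $\lambda_r(U)\mu_r(V)$, and finally
each entry of $UV$ as a linear combination of these products.
Correctness is an equality of coefficients and uses only bilinearity of
the product. So the circuit outputs $\sum_j u_{ij}v_{jk}$ when its inputs
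come from any $\F$-algebra, associative or not.

For every $\epsilon>0$, recursion on one fixed algorithm gives bilinear
circuits of size $O(n^{\omega+\epsilon})$. The exponent $\omega$ depends
only on the characteristic of $\F$. For both facts see
\cite[Chapter 15]{BCS97}. We have $\omega<2.376$ over every field
\cite{CW90}, and $\omega\le 9/4$ over $\mathbb{C}$ \cite{OAI26a}.

\subsection{Identities}

Let $A=(a_{ij})$, $B=(b_{jk})$, $C=(c_{kl})$ and $D=(d_{li})$ be
$n\times n$ matrices of distinct variables.\\

\noindent\textbf{The Associative Law:}\\

Fix a bilinear circuit $M$ for the matrix product. The identity
$\ASSOC_n$ is
\[
\sum_{i,l}\bigl((AB)C\bigr)_{il}\cdot d_{li}
 \;=\;\sum_{i,l}\bigl(A(BC)\bigr)_{il}\cdot d_{li},
\]
where each of the four matrix products is computed by a copy of $M$. Its
size is $O(|M|)$. The matrix $D$ merely packs the $n^2$ equations of
$(AB)C=A(BC)$ into one. A proof of those $n^2$ equations extends to a
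proof of $\ASSOC_n$ with no further use of A5.\\

\noindent\textbf{The Cyclic Law:}\\

The identity $\CYC_n$ says that $\tr((AB)(CD))=\tr((BC)(DA))$:
\[
\sum_{i,k}\Bigl(\sum_j a_{ij}b_{jk}\Bigr)\Bigl(\sum_l c_{kl}d_{li}\Bigr)
\;=\;
\sum_{j,l}\Bigl(\sum_k b_{jk}c_{kl}\Bigr)\Bigl(\sum_i d_{li}a_{ij}\Bigr).
\]
Both sides are formulas of size $O(n^3)$.

In both identities, each side computes the commutative polynomial
\[
T_n=\sum_{i,j,k,l}a_{ij}b_{jk}c_{kl}d_{li}.
\]

\section{Brackets and Filters}

We now interpret circuits in a way that remembers their bracketing, and
describe the automaton that reads it.

\subsection*{Bracketed polynomials}

Let $X$ be a set of variables. Every variable is a \emph{bracketed
monomial}, and if $m$ and $m'$ are bracketed monomials then so is
$(m\,m')$. We identify $(m\,m')$ with $(m'\,m)$, also inside larger
monomials, and make no other identifications. So a bracketed monomial is
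an unordered binary tree with variables at its leaves. Its \emph{degree}
is its number of leaves.

Let $\F\{X\}$ be the vector space whose basis consists of $1$ and the
bracketed monomials. Extend the product $(m\,m')$ bilinearly, with $1$
as the unit. This is the free commutative, nonassociative $\F$-algebra
with unit. We write $p^{(e)}$ for the degree-$e$ part of $p\in\F\{X\}$,
and $\br F$ for the value of a circuit $F$ in $\F\{X\}$.

The \emph{associator} of $u,v,w\in\F\{X\}$ is
\[
[u,v,w]=(uv)w-u(vw).
\]
It is trilinear, and it vanishes if one of its arguments is a scalar.

\subsection*{From proofs to ideals}

\begin{lemma}\label{lem:ideal}
Suppose $F=G$ has a $\PC$ proof in which $k$ lines are instances of
{\rm A5}. Then $\br F-\br G$ lies in an ideal of $\F\{X\}$ generated by
$k$ associators. Here $X$ contains all variables of the proof.
\end{lemma}

\begin{proof}
Let the instances be $U_i\cdot(V_i\cdot W_i)=(U_i\cdot V_i)\cdot W_i$
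for $1\le i\le k$. Let $I$ be the ideal generated by the associators
$[\br{U_i},\br{V_i},\br{W_i}]$. We show by induction that the values of
the two sides of each line differ by an element of $I$.

For the instances of A5 this holds by the choice of $I$. For every other
axiom, the two sides have the same value in $\F\{X\}$. The first three
rules preserve the property because $I$ is a subspace. The last one
preserves it because $uv-u'v'=(u-u')v+u'(v-v')$.
\end{proof}

\subsection{The filter}

Fix four disjoint sets $X_1,X_2,X_3,X_4\subseteq X$. A bracketed
monomial is \emph{transversal} if it has degree $4$ and one leaf in each
$X_i$. A \emph{cherry} of a monomial is a submonomial $(xy)$ in which
$x$ and $y$ are variables. A cherry is \emph{good} if its two leaves lie
one each in $X_1$ and $X_2$, or one each in $X_3$ and $X_4$.

\begin{definition}
A bracketed monomial is \emph{accepted} if it is transversal and has a
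good cherry. The \emph{filter} is the linear map $\Phi:\F\{X\}\to\F[X]$
that sends each accepted monomial to the commutative product of its
leaves, and every other basis element to $0$.
\end{definition}

\begin{lemma}\label{lem:cherry}
Let $m$ be transversal and let $(xy)$ be any cherry of $m$. Then $m$ is
accepted if and only if $(xy)$ is good.
\end{lemma}

\begin{proof}
Either $m=(((xy)z)z')$ or $m=((xy)(zz'))$. In the first case $(xy)$ is
the only cherry. In the second case the two cherries use complementary
pairs of the sets $X_i$, so both are good or neither is.
\end{proof}

\begin{remark}
The filter is an automaton substitution as in \cite{AJS09,AJR15}, with a
tree automaton in place of a word automaton. Its states are the twelve
subsets of $\{1,2,3,4\}$ other than $\{1,3\}$, $\{1,4\}$, $\{2,3\}$ and
$\{2,4\}$. Take a basis vector $e_S$ for each state. Put
$e_Se_{S'}=e_{S\cup S'}$ if $S$ and $S'$ are disjoint and their union is
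a state, and $e_Se_{S'}=0$ otherwise. Substitute $x\,e_{\{i\}}$ for each
$x\in X_i$, and $0$ for the other variables. Then a circuit $F$ has
$\Phi(\br F)$ as the coefficient of $e_{\{1,2,3,4\}}$ in its output.
\end{remark}

\section{Arithmetic Proofs Require Superlinear Length}

\subsection{A transfer theorem}

Call a commutative polynomial \emph{simple} if it has the form
$\ell_1\ell_2\ell_3\ell_4$, where $\ell_i$ is a homogeneous linear form
in the variables $X_i$.

\begin{theorem}[Transfer theorem]\label{thm:transfer}
If $p\in\F\{X\}$ lies in an ideal generated by $k$ associators, then
$\Phi(p)$ is a sum of at most $16k$ simple polynomials.
\end{theorem}

\begin{proof}
The ideal is the sum of the $k$ ideals generated by the individual
associators, and $\Phi$ is linear. So it suffices to treat an element
$p$ of the ideal generated by a single associator $r=[u,v,w]$. Note that
$\Phi(p)=\Phi(p^{(4)})$. We proceed in four steps.

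\begin{enumerate}
\item Removing the constant terms of $u$, $v$ and $w$ does not change
  $r$. Hence $r$ has no terms of degree less than $3$, and
  \begin{align*}
  r^{(3)}&=[u^{(1)},v^{(1)},w^{(1)}],\\
  r^{(4)}&=[u^{(2)},v^{(1)},w^{(1)}]+[u^{(1)},v^{(2)},w^{(1)}]
           +[u^{(1)},v^{(1)},w^{(2)}].
  \end{align*}

\item Since the product is commutative, the ideal generated by $r$ is
  spanned by the elements
  \[
  (\cdots((r\,m_1)\,m_2)\cdots)\,m_t,
  \]
  where $t\ge0$ and the $m_j$ are bracketed monomials. Such an element
  can have a nonzero part of degree $4$ only if $t=0$, or if $t=1$ and
  $m_1$ is a variable. Therefore
  \[
  p^{(4)}=\beta\, r^{(4)}+r^{(3)}\ell
  \]
  for some scalar $\beta$ and some homogeneous linear form $\ell$.

\item We claim that $\Phi(r^{(4)})=0$. By trilinearity, $r^{(4)}$ is a
  linear combination of associators in which one argument is a cherry
  $(xy)$ and the other two are variables. Each of these is a difference
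  of two monomials that have the same leaves and both contain the cherry
  $(xy)$. If these monomials are not transversal, $\Phi$ kills both. If
  they are, Lemma~\ref{lem:cherry} shows that both are accepted or both
  are rejected. In every case $\Phi$ takes the same value on the two.

\item It remains to consider
  \[
  r^{(3)}\ell=\bigl((u^{(1)}v^{(1)})w^{(1)}\bigr)\ell
             -\bigl((v^{(1)}w^{(1)})u^{(1)}\bigr)\ell .
  \]
  For a homogeneous linear form $f$, let $f_i$ be its part in the
  variables $X_i$. For homogeneous linear forms $f,g,h,\ell$, the
  definition of the filter gives
  \[
  \Phi\bigl(((fg)h)\ell\bigr)
   =(f_1g_2+f_2g_1)(h_3\ell_4+h_4\ell_3)
   +(f_3g_4+f_4g_3)(h_1\ell_2+h_2\ell_1).
  \]
  This is a sum of $8$ simple polynomials. So $\Phi(r^{(3)}\ell)$ is a
  sum of $16$ simple polynomials.
\end{enumerate}
By steps 2 and 3, $\Phi(p)=\Phi(r^{(3)}\ell)$, and the theorem follows.
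\end{proof}

\subsection{The lower bound}

\begin{theorem}\label{thm:main}
Over any field, every $\PC$ proof of $\ASSOC_n$ contains at least
$n^4/16$ instances of {\rm A5}, whichever bilinear circuit $M$ is used.
The same holds for $\CYC_n$.
\end{theorem}

\begin{proof}
Let $X_1,X_2,X_3,X_4$ be the sets of entries of $A,B,C,D$, respectively.
Write the identity as $F=G$, and suppose it has a proof with $K$
instances of A5.

\begin{enumerate}
\item We compute the bracketed values of the two sides. A bilinear
  circuit is correct over every $\F$-algebra, in particular over
  $\F\{X\}$. So for $\ASSOC_n$,
  \[
  \br F=\sum_{i,j,k,l}\bigl((a_{ij}b_{jk})c_{kl}\bigr)d_{li},\qquad
  \br G=\sum_{i,j,k,l}\bigl(a_{ij}(b_{jk}c_{kl})\bigr)d_{li}.
  \]
  For $\CYC_n$,
  \[
  \br F=\sum_{i,j,k,l}(a_{ij}b_{jk})(c_{kl}d_{li}),\qquad
  \br G=\sum_{i,j,k,l}(b_{jk}c_{kl})(d_{li}a_{ij}).
  \]

\item In both cases every monomial of $\br F$ contains the good cherry
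  $(a_{ij}b_{jk})$. Every monomial of $\br G$ contains the cherry
  $(b_{jk}c_{kl})$, which is not good. By Lemma~\ref{lem:cherry},
  \[
  \Phi(\br F-\br G)=T_n .
  \]
  By Lemma~\ref{lem:ideal} and Theorem~\ref{thm:transfer}, $T_n$ is a
  sum of at most $16K$ simple polynomials.

\item To a polynomial $P$, associate the matrix whose rows are indexed
  by pairs $(a,c)\in X_1\times X_3$ and whose columns are indexed by
  pairs $(b,d)\in X_2\times X_4$. Its entry is the coefficient of $abcd$
  in $P$. This matrix depends linearly on $P$, and it has rank at most
  $1$ when $P$ is simple.

  For $P=T_n$, the row $(a_{ij},c_{kl})$ has exactly one nonzero entry,
  a $1$ in the column $(b_{jk},d_{li})$. Distinct rows give distinct
  columns. So the matrix of $T_n$ is a permutation matrix of order
  $n^4$.
\end{enumerate}
By subadditivity of rank, $16K\ge n^4$.
\end{proof}

\begin{corollary}\label{cor:superlinear}
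Let $\F$ be any field and let $\epsilon>0$.
\begin{enumerate}
\item There is an explicit family of identities of degree $4$ whose
  $\PC$ proofs have length $\Omega(N^{4/(\omega+\epsilon)})$, where $N$
  is the size of the identity. In particular, some such family needs
  length $\Omega(N^{1.68})$. In characteristic $0$, some such family
  needs length $\Omega(N^{16/9-\epsilon})$.
\item There is an explicit family of identities between formulas whose
  $\PC$ proofs, and hence $\PF$ proofs, have length $\Omega(N^{4/3})$.
\end{enumerate}
\end{corollary}

\begin{proof}
For the first part, take $\ASSOC_n$ with $|M|=O(n^{\omega+\epsilon})$.
Then $N=O(n^{\omega+\epsilon})$, while the length is at least $n^4/16$.
The two special cases follow from $4/2.376>1.68$ and $4/(9/4)=16/9$. For
the second part, take $\CYC_n$, for which $N=O(n^3)$.
\end{proof}

The bound of Theorem~\ref{thm:main} cannot be improved in general.

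\begin{proposition}\label{prop:upper}
If $M$ is the schoolbook circuit, then $\ASSOC_n$ has a $\PC$ proof of
length $O(n^4)$.
\end{proposition}

\begin{proof}
Applying C1 and C2 gate by gate, $O(n^3)$ lines equate each side with
the formula obtained by unfolding it. Bracket all sums from the left.
Adding $n$ equations takes $O(n)$ lines, and so does distributing a
factor over a sum of $n$ terms. Induction on the number of terms, using
$(s+t)+(s'+t')=(s+s')+(t+t')$, proves
$\sum_j(s_j+t_j)=\sum_js_j+\sum_jt_j$ in $O(n)$ lines. Hence two
summations of length $n$ can be exchanged in $O(n^2)$ lines.

For fixed $i$ and $l$, each step of the following chain therefore takes
$O(n^2)$ lines:
\begin{align*}
\sum_k\Bigl(\sum_j a_{ij}b_{jk}\Bigr)c_{kl}
&=\sum_k\sum_j(a_{ij}b_{jk})c_{kl}
 =\sum_k\sum_j a_{ij}(b_{jk}c_{kl})\\
&=\sum_j\sum_k a_{ij}(b_{jk}c_{kl})
 =\sum_j a_{ij}\Bigl(\sum_k b_{jk}c_{kl}\Bigr).
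\end{align*}
Finally, multiply by $d_{li}$ and add over the $n^2$ pairs $(i,l)$.
\end{proof}

\section{Beyond the System $\PC$}

The lower bound does not depend on the particular axioms chosen for
$\PC$. By an \emph{axiom scheme} we mean an equation $P=P'$ between
fixed circuits that compute the same commutative polynomial. Its
instances are obtained by substituting arbitrary circuits for the
variables.

\begin{theorem}\label{thm:stronger}
Proofs of $\ASSOC_n$ and of $\CYC_n$ have length $\Omega(n^4)$ in each of
the following extensions of $\PC$.
\begin{enumerate}
\item Every equation $F=G$ with $\br F=\br G$ is an axiom.
\item A fixed finite set of axiom schemes is added.
\item A circuit may invert any subcircuit that computes a nonzero
  rational function, and $F\cdot F^{-1}=1$ is an axiom for such $F$, as
  in \cite{HT15}.
\end{enumerate}
\end{theorem}

\begin{proof}
In the first extension the proof of Lemma~\ref{lem:ideal} applies
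unchanged.

For the second, each scheme $P=P'$ has a $\PC$ proof. By
Lemma~\ref{lem:ideal} there is a constant $c\ge1$ such that, for every
scheme, $\br P-\br{P'}$ lies in an ideal generated by $c$ associators.
Substitution is an algebra homomorphism, so it maps associators to
associators. Hence the same is true for every instance. The induction of
Lemma~\ref{lem:ideal} now shows that a proof of $F=G$ of length $L$
places $\br F-\br G$ in an ideal generated by $cL$ associators. So
$16cL\ge n^4$.

For the third, let $\K=\F(\xi_x:x\in X)$ with new indeterminates
$\xi_x$. Let $R$ be the quotient of $\K\{X\}$ by the span of the
monomials of degree at least $5$. We evaluate all circuits in $R$ at
$x\mapsto\xi_x+x$. By induction, the constant term of the value of a gate
is its rational function evaluated at $\xi$. So the input $u$ of an
inversion gate has a nonzero constant term. Multiplication by $u$ is then
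a nonzero scalar plus a nilpotent operator on $R$, and so is invertible.
We give the gate the unique value $z$ with $uz=1$. The constant term of
$z$ is the inverse of that of $u$, which continues the induction.

The new axiom holds in $R$, so Lemma~\ref{lem:ideal} carries over.
Theorem~\ref{thm:transfer} also carries over, since its proof involves
only degrees at most $4$. For our identities $\br F-\br G$ is homogeneous
of degree $4$, so the shift by $\xi$ leaves its degree-$4$ part
unchanged. The rank argument of Theorem~\ref{thm:main}, carried out over
$\K$, finishes the proof.
\end{proof}

\begin{remark}
The identity $\ASSOC_n$ holds in every associative algebra. So the
second part also applies to the systems for matrix identities of
\cite{LT13}, in every dimension.
\end{remark}

\begin{remark}
The method has two limits. An identity of size $N$ has at most $N$
variables, so the matrix in Theorem~\ref{thm:main} has at most $N^2$
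rows. It therefore cannot give more than a quadratic bound, and it gives
$N^{2-\epsilon}$ if $\omega=2$. Also, Theorem~\ref{thm:transfer} needs
the generators of the ideal to have no terms of degree below $3$. This
fails for the Boolean axioms $x^2=x$, which is why the argument says
nothing about Extended Frege.
\end{remark}

\section{More on Counting Axioms: Commutativity}

A proof that $f$ vanishes commutatively uses at least $Q(f)$ instances
of A4 \cite{Hru11}. Hrube\v{s} asked for an explicit $f$ in $n$
variables with $Q(f)=\Omega(n^2)$. In this section we come within a
factor $n^\epsilon$ of this, using a word automaton as the filter.

Let $d=2m\ge4$. For $1\le i\le d$, let
$Y_i=\{y_{i,1},\ldots,y_{i,q}\}$, and let $Y$ be the union of these
disjoint sets. Let
\[
W=\sum_{b\in[q]^m}y_{1,b_1}\cdots y_{m,b_m}\,
                  y_{m+1,b_1}\cdots y_{2m,b_m}\ \in\F\langle Y\rangle .
\]
This is a position-indexed form of the polynomial $\sum_w ww$ studied in
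\cite{HWY11,AJR15,Raz26}. Let $W'$ be obtained from $W$ by exchanging the
first two letters of every word, and put
\[
\SWAP_{d,q}=W-W'.
\]
This polynomial has $dq$ variables and vanishes when they commute.

\begin{theorem}\label{thm:comm}
Fix a field and an even $d\ge4$. As $q\to\infty$,
\[
Q(\SWAP_{d,q})\ \ge\ q^{\,2\cos(\pi/d)-o(1)}.
\]
In particular, for every $\epsilon>0$ there is a $d$ such that
$Q(\SWAP_{d,q})\ge(dq)^{2-\epsilon}$ for all large $q$.
\end{theorem}

We need one external result. A \emph{placed tensor} is a tensor over
$\F$ each of whose indices is assigned a point of the Euclidean plane.
Indices at the same point are read as a single index, and an index with
only one value may be dropped. A \emph{wire} of dimension $R$ is the
$R\times R$ identity matrix. Logarithms are to base $2$.

\begin{theorem}[Euclidean pricing \cite{OAI26b}; see
  {\cite[Theorem 2]{Raz26}}]\label{thm:price}
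Over every field there is a function $H$ from placed tensors to
$\mathbb{R}\cup\{-\infty\}$, with $H(0)=-\infty$, that has the following
properties.
\begin{enumerate}
\item[(a)] $H(T\otimes T')=H(T)+H(T')$ for tensors with disjoint sets of
  indices.
\item[(b)] Applying a linear map at each point does not increase $H$.
\item[(c)] A wire of dimension $R$ between points $u$ and $v$ has
  $H=\|u-v\|\log R$.
\item[(d)] If $T_1,\ldots,T_r$ have the same format and the same
  placement in the closed unit disc, then
  $H(T_1+\cdots+T_r)\le\max_iH(T_i)+\pi\log r$.
\end{enumerate}
\end{theorem}

In \cite{Raz26} the coefficient in (d) is half the perimeter of the
convex hull of the points, which is at most $\pi$ here. The placement and
the network of wires in steps 2 and 3 below are taken from
\cite[Section 5]{Raz26}. Our contribution is the reduction in step 1 and
the treatment of short arcs.

\begin{proof}[Proof of Theorem~\ref{thm:comm}]
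Let $f=\SWAP_{d,q}$ and $k=Q(f)\ge1$. Arrange $1,\ldots,d$ on a cycle.
An \emph{arc} is a nonempty proper subset of consecutive positions. We
identify a commutative polynomial that is linear in each $Y_i$ with its
coefficient tensor. Its \emph{rank across} an arc $J$ is its rank as a
matrix, with rows given by the indices in $J$ and columns by the rest.

\begin{enumerate}
\item Consider the automaton with states $1,\ldots,d$ that moves from
  $i$ to $i+1$ modulo $d$ on reading a letter of $Y_i$. Substitute its
  matrices: replace $y\in Y_i$ by $yE_{i,i+1}$, where $E_{i,i+1}$ is a
  $d\times d$ matrix unit and $y$ is now a commuting variable. Any other
  variable is replaced by $0$. Let $\tilde g$ be the image of a
  noncommutative polynomial $g$, and let $\Psi(g)$ be the degree-$d$
  part of $\tr\,\tilde g$.

  The map $\Psi$ keeps exactly the words of length $d$ that visit
  $Y_1,\ldots,Y_d$ in cyclic order. So $\Psi(W')=0$, and $\Psi(f)$ is
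  the commutative image of $W$, which we call $T$.

  \begin{claim}
  $T=\sum_JT_J$, where $J$ ranges over the arcs with $2\le|J|\le d-2$,
  and each $T_J$ has rank at most $R=2d^3k$ across $J$.
  \end{claim}

  To prove the claim, write
  $f=\sum_{s=1}^k\sum_t a_{st}(g_sh_s-h_sg_s)b_{st}$, and put
  $c_s=\sum_tb_{st}a_{st}$. By cyclicity of the trace,
  \[
  \tr\,\tilde f=\sum_{s=1}^k
   \tr\bigl((\tilde g_s\tilde h_s-\tilde h_s\tilde g_s)\,\tilde c_s\bigr).
  \]
  The constant terms of $g_s$ and $h_s$ do not affect the commutator.
  The constant term of $c_s$ contributes a multiple of the trace of a
  commutator, which is $0$. So we may drop all three constant terms.

  For an arc $I$, let $g_I$ be the commutative image of the part of $g$
  whose words visit the sets $Y_i$, $i\in I$, once each and in order. If
  $g$, $h$ and $c$ have no constant terms, then the degree-$d$ part of
  $\tr(\tilde g\tilde h\tilde c)$ is
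  $\sum g_{I_1}h_{I_2}c_{I_3}$. The sum is over the at most $d^3$ ways
  to cut the cycle into three consecutive arcs $I_1,I_2,I_3$.

  So $T$ is a sum of at most $2d^3k$ such products. Since $d\ge4$, a
  longest arc $J$ of a product satisfies $2\le|J|\le d-2$, and the
  product has rank at most $1$ across $J$. Grouping the products by $J$
  proves the claim.

\item Place index $j$ at the point
  $z_j=(\cos(2\pi j/d),\sin(2\pi j/d))$. The tensor $T$ is a product of
  $m$ wires of dimension $q$, each joining two antipodal points. By (a)
  and (c), $H(T)=d\log q$.

\item Fix an arc $J$ as in the claim, and let
  $z_J=\sum_{j\in J}z_j$. Summing a geometric series gives
  \[
  \|z_J\|=\frac{\sin(\pi|J|/d)}{\sin(\pi/d)}
   \ge\frac{\sin(2\pi/d)}{\sin(\pi/d)}=2\cos(\pi/d).
  \]
  Let $0<\tau<1$ and $u=\tau z_J/\|z_J\|$. Take a wire of dimension $q$
  from $z_j$ to $u$ for each $j\in J$, and from $z_j$ to the origin for
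  each $j\notin J$. Add a wire of dimension $R$ from $u$ to the origin.

  A factorization of $T_J$ through dimension $R$ gives two linear
  functionals, one at $u$ and one at the origin, that turn the product
  of these wires into $T_J$. By (a), (b) and (c),
  \[
  H(T_J)\le\Bigl(d-|J|+\sum_{j\in J}\|z_j-u\|\Bigr)\log q+\tau\log R .
  \]
  Since $\sqrt{1+x}\le1+x/2$, we have
  $\|z_j-u\|\le1-\langle z_j,u\rangle+\tau^2/2$. Therefore
  \[
  H(T_J)\le\bigl(d-2\tau\cos(\pi/d)+d\tau^2/2\bigr)\log q+\tau\log R .
  \]

\item There are at most $d^2$ arcs. Combining steps 2 and 3 through (d)
  and dividing by $\tau$, we get
  \[
  \log R\ \ge\ \bigl(2\cos(\pi/d)-d\tau/2\bigr)\log q
   -\frac{2\pi}{\tau}\log d .
  \]
\end{enumerate}
Take $\tau=(\log q)^{-1/2}$. Since $R=2d^3k$ and $d$ is fixed, this gives
$\log k\ge2\cos(\pi/d)\log q-O(\sqrt{\log q})$, as required.
\end{proof}

\begin{remark}
Theorem~\ref{thm:comm} is a bound in terms of the number of variables,
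and it does not reach $\Omega(n^2)$. We do not know whether $Q(f)$ can be
superlinear in the circuit size of $f$.
\end{remark}

\end{document}
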